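\documentclass[a4paper,11pt,reqno]{article}
\usepackage[body=16cm,top=3cm,bottom=4cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathscr M}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Zc}{Z_{\mathrm c}}
\newcommand{\Tm}{\mathfrak T_-}
\newcommand{\fs}{\mathfrak s}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Support theorem for subcritical SPDEs\\ with general Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
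\maketitle

\begin{abstract}
We study the support of the law of a renormalised subcritical SPDE driven by a stationary Gaussian noise. No scale invariance is assumed of the noise or of the kernels. We prove a Stroock--Varadhan theorem for all such equations and generic covariance: the support is the closure of the smoothly controlled solutions whose counterterms range over one coset in the renormalisation group. In particular, every covariance is within an arbitrarily small relative error of one for which this holds. If no divergent tree contains more than three noises, it holds for every covariance, with an explicit coset. From four noises on, genericity cannot be dispensed with. We construct a system of gPAM type on the three dimensional torus, with noise dominated by white noise, whose support contains no controlled solution at all.
\end{abstract}
\tableofcontents

\section{Introduction}

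Regularity structures \cite{Hai14} and paracontrolled distributions \cite{GIP} give a meaning to stochastic PDEs whose nonlinearity is classically undefined. A basic example is the generalised parabolic Anderson model (gPAM)
\begin{equation}\label{eq:gpam}
\mathscr Lu=f(u)\xi,\qquad \mathscr L=\partial_t-\Delta .
\end{equation}
The theory now covers locally subcritical systems
\begin{equation}\label{eq:spde}
(\partial_t-A_i)u_i=F_i(u,\nabla u,\dots)+\sum_bF_{i,b}(u,\nabla u,\dots)\,\xi_b
\qquad\text{on }\RR_+\times\TT^d
\end{equation}
in great generality \cite{BHZ,CH,BCCH,LOTT,HaSt}. One smooths the noise, adds counterterms, and passes to the limit. The counterterms are indexed by a finite dimensional group $\G$, the renormalisation group. For a smooth function $h$ and $g\in\G$, we write $\mathscr S(h,g)$ for the classical solution of \eqref{eq:spde} with $\xi$ replaced by $h$ and with the counterterms given by $g$. We call it a \emph{controlled solution}. This paper asks whether the support of the law of $u$ is always the closure of a family of controlled solutions.

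\medskip

For SDEs this is the theorem of Stroock and Varadhan \cite{SV}. It was extended to the stochastic heat equation in \cite{BMS}, and reproved with rough paths in \cite{LQZ}. Chouk and Friz \cite{CF} obtained the first such theorem for a singular SPDE, namely \eqref{eq:gpam} with white noise on $\TT^2$. They found that the divergent counterterm survives in the support as a free parameter. They also raised the problem of a support theorem for all subcritical SPDEs.

After the work \cite{TW} on $\Phi^4_2$, the main advance is due to Hairer and Sch\"onbauer \cite{HS}. For a large class of equations they showed that the support is the closure of the $\mathscr S(h,g)$ with $g$ in one coset of a subgroup of $\G$. Their noise is white or approximately self-similar, their kernels are homogeneous near the origin, and they impose further conditions on the trees of the regularity structure. Scaling is central to their proof, since it produces the oscillations that cancel the counterterms. The solution theory, in contrast, only needs upper bounds on kernels and covariances. To our knowledge, it has remained open whether a support theorem holds in that generality.

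\medskip

We show that it holds generically, and that it can fail. Let $\xi$ be a centred stationary Gaussian noise with spectral density $C$, subject to the usual power law upper bound of Section~\ref{sec:wp}. Fix a locally finite partition of unity $(\rho_j)_{j\ge1}$ in frequency space, made of even, nonnegative, compactly supported functions, for instance a dyadic one. Then $\xi=\sum_j\xi_j$ in law, where the \emph{layers} $\xi_j$ are independent smooth Gaussian fields with spectral densities $\rho_jC$. For a sequence of amplitudes $a\in[0,2]^\NN$ we set
$$
\xi^a=\sum_{j\geq1}a_j\xi_j ,
$$
and we denote by $u^a$ the BPHZ renormalised solution of \eqref{eq:spde} driven by $\xi^a$. Let $\Hc_j$ be the Cameron--Martin space of $\xi_j$, and let $\Hc=\sum_j\Hc_j$ be the algebraic sum. It consists of smooth functions and is dense in the Cameron--Martin space of $\xi$. Our main result is the following.

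\begin{theorem}\label{th:main}
Consider any equation and noise as in Section~\ref{sec:wp}, and let $\delta\in(0,1)$. There is a dense $G_\delta$ subset of $[1-\delta,1+\delta]^\NN$, for the product topology, such that for every $a$ in this subset there exist a closed connected subgroup $\G_0\subseteq\G$ and $c\in\G$ with
\begin{equation}\label{eq:SV}
\supp(\mathrm{Law}\,u^a)=\overline{\{\mathscr S(h,g):\ h\in\Hc,\ g\in\G_0c\}} .
\end{equation}
This support does not change if $u^a$ is further renormalised by an element of $\G_0$.
\end{theorem}

The spectral density of $\xi^a$ lies between $(1-\delta)^2C$ and $(1+\delta)^2C$ at every frequency. Thus an arbitrarily small relative change of the covariance suffices for the support theorem to hold, whatever the equation. For equations that are not too singular, no change is needed.

\begin{theorem}\label{th:three}
Assume in addition that every tree of negative degree contains at most three noises. Let $n$ be the number of those containing exactly two, and let $v_j\in\RR^n$ be the vector of BPHZ constants of the layer $\xi_j$. Set
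$$
W=\Big\{\ell\in\RR^n:\sum_j|\ell\cdot v_j|<\infty\Big\},\qquad
\mathscr A=\Big\{c\in\RR^n:\ \ell\cdot c=\sum_j\ell\cdot v_j\ \text{ for all }\ell\in W\Big\}.
$$
Then the solution $u$ driven by $\xi$ itself satisfies
$$
\supp(\mathrm{Law}\,u)=\overline{\{\mathscr S(h,c):\ h\in\Hc,\ c\in\mathscr A\}} .
$$
\end{theorem}

In words, the counterterms are free in the directions in which their defining series fails to converge absolutely, and they take their limiting value in the others. The theorem applies to all systems of gPAM type,
\begin{equation}\label{eq:system}
\mathscr Lu=f(u)\xi+\Gamma(u)(\nabla u,\nabla u),
\end{equation}
with smooth coefficients and spatial noise on $\TT^d$, $d\ge2$, as soon as $|C(k)|\lesssim(1+|k|)^{4-2\alpha-d}$ for some $\alpha>1/2$. For the scalar equation \eqref{eq:gpam}, the constant in front of $f'f$ ranges over $\RR$ if $\sum_{k\neq0}C(k)|k|^{-2}=\infty$, and can be fixed to one value otherwise. White noise on $\TT^2$, treated in \cite{CF}, is a case with $\alpha=1$.

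On $\TT^3$ the condition reads $|C(k)|\lesssim(1+|k|)^{-\eta}$ for some $\eta>0$. Our last result shows that $\eta=0$ cannot be allowed. Write $\partial=\partial_{x_1}$ and consider, for $\lambda>0$ and with zero initial data,
\begin{equation}\label{eq:counter}
\left\{
\begin{aligned}
&\mathscr Ly_i=\lambda\xi_i,\qquad i=1,\dots,4,\\
&\mathscr Lw_1=\partial y_1\,\partial y_2,\qquad \mathscr Lw_2=(\partial y_3)^2,\\
&\mathscr Lz_1=|\partial w_1|^2+|\partial w_2|^2,\qquad \mathscr Lz_2=|\partial y_4|^2 .
\end{aligned}\right.
\end{equation}
Here $\xi_i$, $y_i$ and $w_i$ are complex valued. Taking real and imaginary parts gives a system of the form \eqref{eq:system} with constant $f$ and $\Gamma$.

\begin{theorem}\label{th:counter}
There are Fourier multipliers $m_1,\dots,m_4$, with $|\partial_k^\mu m_i(k)|\le C_\mu(1+|k|)^{-|\mu|}$ for all multi-indices $\mu$, with the following property. Let $\zeta$ be complex white noise on $\TT^3$ and $\xi_i=m_i(D)\zeta$. Let $\Sigma_\lambda$ be the support of the BPHZ solution of \eqref{eq:counter} in $C([0,1],\mathcal C^\beta(\TT^3))$, for any fixed $\beta<1/2$. Then:
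\begin{enumerate}
\item[(i)] No element of $\Sigma_\lambda$ has $y_2(1,\cdot)\in H^1(\TT^3)$. In particular, $\Sigma_\lambda$ contains no controlled solution, for any smooth control and any counterterms.
\item[(ii)] $\Sigma_\lambda\cap\Sigma_{\lambda'}=\emptyset$ whenever $\lambda\neq\lambda'$.
\end{enumerate}
\end{theorem}

The negative trees of \eqref{eq:counter} contain at most four noises. Hence the word ``generic'' cannot be removed from Theorem~\ref{th:main}, and ``three'' cannot be improved in Theorem~\ref{th:three}. Part (ii) says that the support determines the intensity of the noise. This is opposite to the classical theorem, where the support of a Stratonovich SDE does not depend on it.

Theorem~\ref{th:main} neither computes $\G_0$ nor decides whether a prescribed covariance is a good one. It therefore does not contain the result of \cite{HS}. The noise in Theorem~\ref{th:counter} has a spectral density that vanishes at many frequencies. Equivalently, it is white noise entering through operators of order zero.

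\medskip

As in \cite{LQZ,CF,HS}, we work with the enhanced noise and look for a point of its support lying over the zero noise. Unlike \cite{CF,HS}, we construct no oscillating controls. We use instead Fort's theorem \cite{Fort} that a semicontinuous set valued map is generically continuous. We combine it with an argument on polynomial curves, modelled on the way extra invariance is obtained for unipotent flows (see \cite{Morris}). The set $\mathscr A$ is the one familiar from the L\'evy--Steinitz rearrangement theorem \cite{Ros}.

\section{Well-posedness results}\label{sec:wp}

This section lists the known results that we use. Sections~\ref{sec:supp} and~\ref{sec:proof} use the theory of regularity structures only through these statements.

\subsection{Models and the renormalisation group}

The noise lives on a product $\mathbb D$ of lines and circles, with a scaling $\fs$. For \eqref{eq:spde} we take $\mathbb D=\RR\times\TT^d$. If the noise does not depend on time, we take $\mathbb D=\TT^d$ and integrate the kernels over time.

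We fix the reduced regularity structure of \cite{BHZ} for a complete subcritical rule, truncated at a finite degree. The noise symbols $\Xi_b$ have negative degree, and each node carries at most one noise, which is not differentiated. The kernels are translation invariant and satisfy the usual bounds and moment conditions \cite[Assumptions 5.1 and 5.4]{Hai14}. Abstract integration vanishes on polynomials, so every tree of negative degree contains a noise.

Let $\Tm$ be the finite set of trees of negative degree which generate the renormalisation Hopf algebra, and let $\G$ be its character group. Let $\Zc(h)$ be the canonical lift of $h\in C^\infty=C^\infty(\mathbb D)$. Let $\M$ be the closure of $\{g\Zc(h):g\in\G,\ h\in C^\infty\}$ in the space of admissible models. It is separable and metrisable, and $\Zc:C^\infty\to\M$ is continuous.

\begin{proposition}\label{prop:facts}
The following hold; see \cite[Section 6]{BHZ} for (i)--(iii) and \cite[Section 2]{HS} for (iv).
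\begin{enumerate}
\item[(i)] In the coordinates $(g(\tau))_{\tau\in\Tm}$, $\G$ is a unipotent group with polynomial product and inverse. The coproduct defining the product preserves the total number of noises. The group acts continuously on $\M$, and we write the action on the left.
\item[(ii)] Let $\boldsymbol\Pi^Z$ be the uncentred realisation map of a model $Z$, and let $\varphi$ be a test function with integral one. There is a total order $\prec$ on $\Tm$ such that
$$
(\boldsymbol\Pi^{gZ}\tau)(\varphi)=g(\tau)+P_\tau\big((g(\sigma))_{\sigma\prec\tau},Z\big),\qquad\tau\in\Tm,
$$
where $P_\tau$ is continuous.
\item[(iii)] The BPHZ character of a smooth stationary noise $\eta$, evaluated at $\tau$, is a universal linear combination of products of expectations $\EE(\boldsymbol\Pi^{\Zc(\eta)}\sigma)(0)$. In each product the total number of noises is that of $\tau$.
\item[(iv)] There is a continuous map $C^\infty\times\M\ni(h,Z)\mapsto T_hZ\in\M$ such that $T_h\,g\Zc(h')=g\Zc(h+h')$.
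\end{enumerate}
\end{proposition}

By density, $T_h$ commutes with $\G$ and $T_hT_{h'}=T_{h+h'}$.

\subsection{Convergence of the renormalised equation}

We assume that every tree other than the $X^k\Xi_b$ has degree larger than $-|\fs|/2$. We fix numbers $s_b$ larger than the degrees of the $\Xi_b$, and we consider centred stationary Gaussian noises whose spectral density matrix satisfies
\begin{equation}\label{eq:density}
C_{bb}(k)\le\Lambda\,(1+|k|_\fs)^{-2s_b-|\fs|}
\end{equation}
for some $\Lambda$. Such a noise satisfies the spectral gap inequality of \cite{HaSt}, with a constant controlled by $\Lambda$.

\begin{theorem}[Hairer and Steele \cite{HaSt}]\label{th:bphz}
To every noise satisfying \eqref{eq:density} is associated its BPHZ model, a random element of $\M$. It is the limit of the BPHZ lifts of the mollified noise. For a smooth noise it is the canonical lift renormalised by the BPHZ character. If a sequence of noises satisfies \eqref{eq:density} with the same $\Lambda$ and converges in law, then the BPHZ models converge in law to the BPHZ model of the limit.
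\end{theorem}

The paper \cite{HaSt} is written on the whole space. It applies equally to periodic noise, because the spectral gap inequality is only needed for functionals of the noise in a fixed bounded set.

Finally, we assume that \eqref{eq:spde} satisfies the hypotheses of \cite{BCCH}, and we fix an initial condition in the sense explained there.

\begin{theorem}[\cite{Hai14,BCCH}]\label{th:sol}
There is a continuous map $\Psi$ from $\M$ into a metrisable space of trajectories, with a cemetery state allowing for explosion, such that $\Psi(g\Zc(h))=\mathscr S(h,g)$ for all $h\in C^\infty$ and $g\in\G$.
\end{theorem}

The BPHZ solution is the image of the BPHZ model under $\Psi$. The supports and closures in Theorems~\ref{th:main} and~\ref{th:three} refer to this space of trajectories.

\section{Support theorem}\label{sec:supp}

\subsection{The strategy, and changing finitely many amplitudes}

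Give $\mathbb A=[0,2]^\NN$ the product topology. For $a\in\mathbb A$, let $\hat Z(a)$ be the BPHZ model of $\xi^a$, and let $S(a)\subseteq\M$ be the support of its law. The noises $\xi^a$ satisfy \eqref{eq:density} uniformly, and they depend continuously on $a$ in probability. Theorem~\ref{th:bphz} therefore gives
\begin{equation}\label{eq:cont}
a^n\to a\ \text{ in }\mathbb A\quad\Longrightarrow\quad\hat Z(a^n)\to\hat Z(a)\ \text{ in law}.
\end{equation}
We write $a^{\le N}$ for $a$ with the entries of index $j>N$ set to zero, and $a^{>N}=a-a^{\le N}$. If $a$ is finitely supported, then $\hat Z(a)=g(a)\Zc(\xi^a)$ with $g(a)\in\G$ deterministic. By Proposition~\ref{prop:facts}(iii), $g(a)(\tau)$ is a homogeneous polynomial in $a$, whose degree is the number of noises in $\tau$. In particular $g(0)$ is the identity and $\hat Z(0)=\Zc(0)$.

The plan is as follows. Changing finitely many amplitudes moves $S(a)$ by an element $\gamma$ of $\G$, which is a polynomial of bounded degree in the new amplitudes. At a point where $a\mapsto S(a)$ is continuous, changes at high frequencies hardly move the support, so $\gamma$ must be close to the stabiliser of $S(a)$. This is a priori known only for new amplitudes in $[1-\delta,1+\delta]$. Being a statement about polynomials, it extends to amplitude zero. We can thus switch off the high frequencies at almost no cost.

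We first show that a renormalisation can be read off from the laws of the models.

\begin{lemma}\label{lem:proper}
Let $Y_n$ be random models and let $k_n\in\G$ be deterministic. If $Y_n\to Y$ and $k_nY_n\to Y'$ in law, then $k_n$ converges. Its limit is the unique $k\in\G$ such that $kY$ has the law of $Y'$.
\end{lemma}

\begin{proof}
We argue by induction along $\prec$. Suppose that $k_n(\sigma)$ converges for all $\s\prec\tau$. Then $R_n=P_\tau((k_n(\sigma))_{\sigma\prec\tau},Y_n)$ converges in law. By Proposition~\ref{prop:facts}(ii), so does $k_n(\tau)+R_n$. This forces the numbers $k_n(\tau)$ to be bounded and to have a single limit point. Hence $k_n\to k$, and $kY$ has the law of $Y'$ by continuity of the action. If $k'$ has the same property, apply what we just proved to the sequence $k,k',k,k',\dots$ with $Y_n=Y$.
\end{proof}

We write $a\sim a'$ if $a$ and $a'$ differ in finitely many entries.

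\begin{lemma}\label{lem:cocycle}
For $a\sim a'$ in $\mathbb A$, the limit
$$
\gamma(a',a)=\lim_{K\to\infty}g(a'^{\le K})\,g(a^{\le K})^{-1}
$$
exists, and $\gamma(a'',a)=\gamma(a'',a')\gamma(a',a)$. Moreover:
\begin{enumerate}
\item[(i)] If $a$ and the entries of $a'$ beyond $M$ are fixed, then $\gamma(a',a)$ is a polynomial in $(a'_1,\dots,a'_M)$. Its degree is bounded in terms of the regularity structure alone.
\item[(ii)] If all entries of $a$ are positive, then $S(a)$ is invariant under $T_h$ for $h\in\Hc$, and
$$S(a')\subseteq\gamma(a',a)S(a).$$
Equality holds if all entries of $a'$ are positive as well.
\item[(iii)] Let $a^{N,M}=a^{\le N}+a^{>M}$ for $N<M$. Then $\gamma(a^{N,M},a^{>M})\to g(a^{\le N})$ as $M\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a\in\mathbb A$ and $M$. Put $b=a^{>M}$ and $\eta=\xi^{a^{\le M}}$, a smooth field which is independent of $\xi^b$. For $K\ge M$, Proposition~\ref{prop:facts}(iv) gives
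$$
\hat Z(a^{\le K})=g(a^{\le K})\,g(b^{\le K})^{-1}\;T_\eta\hat Z(b^{\le K}).
$$
As $K\to\infty$, the left side converges in law to $\hat Z(a)$. By independence and continuity of $T$, the model $T_\eta\hat Z(b^{\le K})$ converges in law to $T_\eta\hat Z(b)$. Lemma~\ref{lem:proper} shows that $\gamma(a,b)$ exists and that
\begin{equation}\label{eq:split}
\hat Z(a)\ \overset{\rm law}{=}\ \gamma(a,a^{>M})\,T_\eta\hat Z(a^{>M}).
\end{equation}
If $a'$ agrees with $a$ beyond $M$, then $\gamma(a',a)=\gamma(a',b)\gamma(a,b)^{-1}$ exists too. The cocycle identity follows from the definition. Property (i) holds because a pointwise limit, on a cube, of polynomials of bounded degree is a polynomial of that degree.

The support of $\eta$ in $C^\infty$ is the closure of its Cameron--Martin space \cite[Theorem 3.6.1]{Bog}. This space is the sum $E(a)$ of the $\Hc_j$ with $j\le M$ and $a_j>0$. So \eqref{eq:split} and independence give
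$$
S(a)=\gamma(a,b)\;\overline{\{T_hY:\ h\in E(a),\ Y\in S(b)\}} .
$$
The same formula holds for $a'$, with the same $b$. If all entries of $a$ are positive, then $E(a')\subseteq E(a)=\Hc_1+\dots+\Hc_M$, with equality if all entries of $a'$ are positive. Since $M$ can be taken arbitrarily large, this proves (ii).

For (iii), apply \eqref{eq:split} to $a^{N,M}$, so that $\eta=\xi^{a^{\le N}}$, and let $M\to\infty$. By \eqref{eq:cont}, the left side converges in law to $g(a^{\le N})\Zc(\eta)$, and $T_\eta\hat Z(a^{>M})$ converges in law to $T_\eta\Zc(0)=\Zc(\eta)$. We conclude by Lemma~\ref{lem:proper}.
\end{proof}

We shall repeatedly use the following consequence of the portmanteau theorem. If $Y_n\to Y$ in law, and every $Y_n$ lies almost surely in a closed set $F$, then $F$ contains the support of the law of $Y$.

\subsection{Support theorem for the enhanced noise}

Let $X=[1-\delta,1+\delta]^\NN$. We call $a\in X$ \emph{regular} if, whenever $a^n\to a$ in $X$, $Y_n\in S(a^n)$ and $Y_n\to Y$, we have $Y\in S(a)$. The next lemma is an instance of Fort's theorem \cite{Fort}; we include the short proof.

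\begin{lemma}\label{lem:fort}
The regular points contain a dense $G_\delta$ subset of $X$. If $a$ is regular, $a^n\to a$ in $X$, $k_n\to k$ in $\G$ and $S(a^n)=k_nS(a)$, then $kS(a)=S(a)$.
\end{lemma}

\begin{proof}
Let $(U_i)$ be a countable base of the topology of $\M$. The set
$$O_i=\{a\in X:S(a)\cap U_i\ne\emptyset\}=\{a\in X:\mathbb P(\hat Z(a)\in U_i)>0\}$$
is open, by \eqref{eq:cont}. Its boundary is therefore closed and nowhere dense. By Baire's theorem, $X\setminus\bigcup_i\partial O_i$ is a dense $G_\delta$.

Suppose that $a$ is not regular, and take $a^n$, $Y_n$ and $Y\notin S(a)$ witnessing this. Some $U_i$ contains $Y$ and misses $S(a)$. Then $a\notin O_i$, while $a^n\in O_i$ for large $n$. Hence $a\in\partial O_i$, which proves the first claim.

For the second claim, regularity gives $kS(a)\subseteq S(a)$. On the other hand, $k_n^{-1}\hat Z(a^n)$ lies in $S(a)$ almost surely and converges in law to $k^{-1}\hat Z(a)$. Hence $k^{-1}S(a)\subseteq S(a)$.
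\end{proof}

\begin{theorem}\label{th:model}
Let $a\in X$ be regular. Let $\G_0$ be the identity component of the closed subgroup $\G_1=\{k\in\G:kS(a)=S(a)\}$. Then there exists $c\in\G$ such that
$$
S(a)=\overline{\{g\Zc(h):\ h\in\Hc,\ g\in\G_0c\}} .
$$
\end{theorem}

The subgroup $\G_0$ need not be normal, so we work on the space of cosets $g\G_0$. Lemma~\ref{lem:malcev} provides a polynomial map $\pi:\G\to\RR^m$ whose fibres are these cosets. It also provides a continuous map $s:\RR^m\to\G$ with $\pi\circ s=\mathrm{id}$ and $s(0)=1$. Note that
\begin{equation}\label{eq:section}
gS(a)=s(\pi(g))\,S(a)\qquad\text{for all }g\in\G .
\end{equation}
The following lemma is the heart of the proof.

\begin{lemma}\label{lem:key}
We have $\ \lim_{N\to\infty}\ \sup_{M>N}\big|\pi\big(\gamma(a^{N,M},a)\big)\big|=0$.
\end{lemma}

\begin{proof}
Since $\G_0$ is open in $\G_1$, there is $r_0>0$ such that $s(x)\notin\G_1$ for $0<|x|\le r_0$. Fix $r\in(0,r_0]$. Let $X_N$ be the set of $a'\in X$ with $a'\sim a$ and $a'^{\le N}=a^{\le N}$. We claim that, for $N$ large enough,
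\begin{equation}\label{eq:small}
|\pi(\gamma(a',a))|<r\qquad\text{for all }a'\in X_N .
\end{equation}
The sets $X_N$ decrease. So if the claim is false, every $X_N$ contains a point $a'$ violating \eqref{eq:small}. The segment from $a$ to $a'$ lies in $X_N$. Along it, $\pi(\gamma(\cdot,a))$ is continuous by Lemma~\ref{lem:cocycle}(i), and it starts from $0$. We thus find $b^N\in X_N$ such that $x_N=\pi(\gamma(b^N,a))$ has norm exactly $r$.

Now $b^N\to a$, and $S(b^N)=s(x_N)S(a)$ by Lemma~\ref{lem:cocycle}(ii) and \eqref{eq:section}. Along a subsequence, $x_N\to x$ with $|x|=r$. Lemma~\ref{lem:fort} gives $s(x)\in\G_1$, which is a contradiction. This proves \eqref{eq:small}.

Take such an $N$ and any $M>N$. For $t\in[0,2]$, let $a(t)$ be obtained from $a$ by replacing all entries of index $j\in(N,M]$ by $t$. The function $q(t)=\pi(\gamma(a(t),a))$ is a polynomial whose degree is bounded independently of $N$ and $M$. By \eqref{eq:small}, $|q|\le r$ on $[1-\delta,1+\delta]$. All norms on polynomials of bounded degree are equivalent, so $|q(0)|\le Cr$, with $C$ independent of $r$, $N$ and $M$. Since $a(0)=a^{N,M}$, the lemma follows.
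\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:model}]
Write $g_N=g(a^{\le N})$ and $p_M=\gamma(a^{>M},a)$. The cocycle identity reads
\begin{equation}\label{eq:factor}
\gamma(a^{N,M},a)=\gamma(a^{N,M},a^{>M})\,p_M .
\end{equation}
By Lemma~\ref{lem:cocycle}(iii), the first factor on the right tends to $g_N$ as $M\to\infty$. Fix an $N$ for which the supremum in Lemma~\ref{lem:key} is finite. Since $\G$ acts continuously on $\G/\G_0\cong\RR^m$, \eqref{eq:factor} shows that $\pi(p_M)$ is bounded. Choose a subsequence along which $s(\pi(p_M))$ converges, and call the limit $c^{-1}$.

\emph{Controlled models belong to the support.} By Lemma~\ref{lem:cocycle}(ii) and \eqref{eq:section}, almost surely
$$s(\pi(p_M))^{-1}\hat Z(a^{>M})\in S(a).$$
Along the subsequence these models converge in law to $c\Zc(0)$, by \eqref{eq:cont}. Hence $c\Zc(0)\in S(a)$. The set $S(a)$ is invariant under $\G_0$ and under $T_h$ for $h\in\Hc$. It therefore contains $g\Zc(h)$ for all $g\in\G_0c$ and $h\in\Hc$.

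\emph{Controlled models are dense in the support.} For each $N$, let $M\to\infty$ in \eqref{eq:factor} along the same subsequence. This gives $\pi(\gamma(a^{N,M},a))\to\pi(g_Nc^{-1})$. By Lemma~\ref{lem:key}, $\pi(g_Nc^{-1})\to0$ as $N\to\infty$. Thus $k_N=s(\pi(g_Nc^{-1}))$ tends to the identity, and $k_N^{-1}g_N\in\G_0c$. The models
$$
k_N^{-1}\hat Z(a^{\le N})=k_N^{-1}g_N\,\Zc(\xi^{a^{\le N}})
$$
converge in law to $\hat Z(a)$. Since $\xi^{a^{\le N}}$ lies almost surely in the $C^\infty$ closure of $\Hc$, they lie almost surely in the closure of $\{g\Zc(h):h\in\Hc,\ g\in\G_0c\}$. This closed set therefore contains $S(a)$.
\end{proof}

\begin{remark}
The proof identifies the coset as the limit of the BPHZ characters, in the sense that $g_Nc^{-1}\G_0\to\G_0$.
\end{remark}

\begin{remark}
Gaussianity entered only through Theorem~\ref{th:bphz} and the linearity of the support of each layer. The same proof therefore covers independent, centred, smooth, stationary layers whose supports are linear spaces, provided the $\xi^a$ satisfy the spectral gap inequality of \cite{HaSt} uniformly. An example on the torus is a noise with independent Fourier coefficients, each a multiple of a variable with density proportional to $e^{-|z|}$ on $\mathbb C$.
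\end{remark}

\subsection{The case of at most three noises}

Assume now that every tree in $\Tm$ contains at most three noises. Identify $\RR^n$ with the characters that vanish on all trees in $\Tm$ other than those with two noises. Contracting a subtree with two noises leaves at most one noise, so by Proposition~\ref{prop:facts}(i) these characters form a subgroup on which the group law is addition.

The law of $\xi^a$ does not change if some $a_j$ changes sign. The homogeneous polynomial $g(a)(\tau)$ is therefore even in each $a_j$. Hence
$$
g(a)=\sum_ja_j^2v_j,\qquad\gamma(a',a)=\sum_j(a_j'^2-a_j^2)v_j .
$$
Let $\mathbf 1=(1,1,\dots)$, so that $\xi=\xi^{\mathbf 1}$.

\begin{theorem}\label{th:model3}
We have $S(\mathbf 1)=\overline{\{c\Zc(h):\ h\in\Hc,\ c\in\mathscr A\}}$.
\end{theorem}

\begin{proof}
Let $P$ be the orthogonal projection onto $W$, and put $g_M=\sum_{j\le M}v_j$. The series $c_*=\sum_jPv_j$ converges absolutely, and $\mathscr A=c_*+W^\perp$. In particular, the distance from $g_M$ to $\mathscr A$ tends to zero. The inclusion $\subseteq$ follows exactly as in the last step of the proof of Theorem~\ref{th:model}.

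Conversely, let $c\in\mathscr A$. Lemma~\ref{lem:steinitz} gives numbers $\theta_j\in[-1,1]$ for $j>M$, finitely many of them nonzero, such that
$$
\Big|\sum_{j>M}\theta_jv_j-(1-P)(g_M-c)\Big|\le\frac1M .
$$
Define $b^M\in\mathbb A$ by $b^M_j=0$ for $j\le M$, and $b^M_j=(1+\theta_j)^{1/2}$ for $j>M$. Then $b^M\sim\mathbf 1$ and $b^M\to0$. Moreover,
$$
\gamma(b^M,\mathbf 1)=-g_M+\sum_{j>M}\theta_jv_j=-Pg_M-(1-P)c+O(1/M)\longrightarrow-c .
$$
By Lemma~\ref{lem:cocycle}(ii), $\gamma(b^M,\mathbf 1)^{-1}\hat Z(b^M)\in S(\mathbf 1)$ almost surely. Letting $M\to\infty$ gives $c\Zc(0)\in S(\mathbf 1)$. We conclude by invariance under the $T_h$.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:three}}\label{sec:proof}

We have $u^a=\Psi(\hat Z(a))$, and $\Psi$ is continuous. The support of the law of $u^a$ is therefore the closure of $\Psi(S(a))$. It is also the closure of the image of any dense subset of $S(a)$.

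Since $\Psi(g\Zc(h))=\mathscr S(h,g)$, Lemma~\ref{lem:fort} and Theorem~\ref{th:model} give \eqref{eq:SV} on a dense $G_\delta$ subset of $X$. For $k\in\G_0$, the models $k\hat Z(a)$ and $\hat Z(a)$ have the same support, and so do the corresponding solutions. This proves Theorem~\ref{th:main}. Theorem~\ref{th:three} follows in the same way from Theorem~\ref{th:model3}.

It remains to check the assertions made about \eqref{eq:system}. Take $s_b=\alpha-2$, and give the noise the degree $\alpha'-2$ with $1/2<\alpha'<\min(\alpha,1)$. A tree with $p\geq2$ noises has degree at least $p\alpha'-2$. This exceeds $-d/2$ when $d\ge2$, and it is positive when $p\ge4$. So Theorem~\ref{th:three} applies.

For the scalar equation \eqref{eq:gpam}, the only negative tree with two noises is $\Xi\,\mathcal I(\Xi)$. Up to a normalising factor and a summable error, $v_j=-\sum_{k\ne0}\rho_j(k)C(k)|k|^{-2}$. Thus $\mathscr A=\RR$ if $\sum_{k\ne0}C(k)|k|^{-2}$ diverges, and $\mathscr A$ is a single point otherwise. \qed

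\section{Proof of Theorem \ref{th:counter}}

We build the noise from blocks at widely separated frequencies. Let $x_n$ be the normalised mean square of the $n$-th block; it is typically close to $\lambda^2$. The block will contribute at least about $\kappa_nx_n^2$ to the mean of $z_1$, and about $\kappa_nx_n$ to the mean of $z_2$. After renormalisation, $z_1-2\lambda^2z_2$ then controls $\sum_n\kappa_n(x_n-\lambda^2)^2$. This is a sum of squares, so no modification of one block can make up for switching off another.

We use $\TT^3=(\RR/2\pi\mathbb Z)^3$ with its normalised measure. We write $e_k(x)=e^{ik\cdot x}$, and $\|\cdot\|$ for the $L^2(\TT^3)$ norm. The Fourier coefficients $\hat\zeta(k)$ are independent standard complex Gaussian variables. In this section $C$ denotes a numerical constant.

\subsection{Construction of the noise}

For an integer $L$, put
$$\eps(L)=3^{-L^2},\qquad\kappa(L)=\tfrac12\eps(L)^4L^2 .$$
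Let $m_0$ be a large numerical constant. Let $(L_n)_{n\ge1}$ be the nondecreasing sequence in which $2^m$ appears $\lceil1/\kappa(2^m)\rceil$ times, for each $m\ge m_0$. With $\eps_n=\eps(L_n)$ and $\kappa_n=\kappa(L_n)$, we have
\begin{equation}\label{eq:kappa}
\sum_n\kappa_n=\infty,\qquad\sum_n\frac{\kappa_n}{L_n}<\infty .
\end{equation}
We choose integers $N_n$ inductively. Each one is taken so large, given $L_n$ and the earlier blocks, that
\begin{equation}\label{eq:N}
N_n/L_n\ge3^{L_{n-1}+1}N_{n-1}\quad(n\geq2),\qquad\eps_n^2N_n\ge1,
\end{equation}
and that \eqref{eq:transient} and \eqref{eq:cross} below hold. These choices will not depend on $\lambda$. When working within one block we often drop the index $n$.

Fix a real $\chi\in C_c^\infty(\RR^3)$, supported in the open unit ball, with $\chi(0)=1$. For $r=1,\dots,L$, let $p_r=(3^rN,0,0)$, and let $B_r$ be the ball with centre $p_r$ and radius $N/L$. Put $\nu=\sum_{k\in\mathbb Z^3}\chi(Lk/N)^2\asymp(N/L)^3$, and
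$$
\beta_{1,r}=\eps\sqrt N\,3^r,\qquad\beta_{2,r}=\eps\sqrt N,\qquad\beta_{3,r}=\eps\sqrt N\,3^{r/2},\qquad\beta_{4,r}=\sqrt{\kappa/L}.
$$
Define
$$
m_j(k)=\frac{|k|^2}{ik_1}\,\beta_{j,r}\,\nu^{-1/2}\chi\big(L(k-p_r)/N\big)\qquad\text{for }k\in B_r,\quad j=1,\dots,4,
$$
and let $m_j=0$ outside the balls of all blocks. On $B_r$ we have $|k|\le2\cdot3^LN$, and
$$
|\partial_k^\mu m_j(k)|\le C_\mu\,\eps\,9^LL^{3/2}(L/N)^{|\mu|}\le C_\mu\,\eps\,9^LL^{3/2}(2L3^L)^{|\mu|}\,|k|^{-|\mu|}.
$$
By the choice of $\eps(L)$, these are the bounds claimed in the theorem.

The real and imaginary parts of the $\xi_j$ form a stationary Gaussian noise with bounded spectral density. So Section~\ref{sec:wp} applies, with $s_b=-3/2$. The system \eqref{eq:counter} is triangular, so it does not explode.

Its BPHZ counterterms are constants. Indeed, a non-constant counterterm would come from an unplanted tree in which one of the two gradient factors at some node is left free. Such a tree has negative degree only if it has at most two noises. With one noise, its constant vanishes by symmetry. With two noises, it requires a product of $\partial y_j$ with the derivative of a component other than the $y$'s, and there is no such product in \eqref{eq:counter}.

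Let $u_K$ be the BPHZ solution driven by the first $K$ blocks of $\lambda\xi$. It is the classical solution of \eqref{eq:counter} with deterministic constants added to the equations for $w$ and $z$. By Theorems~\ref{th:bphz} and~\ref{th:sol}, $u_K$ converges in law, in $C([0,1],\mathcal C^\beta)$, to the BPHZ solution $u$.

Introduce the envelopes
$$
A_r=\lambda\,\nu^{-1/2}\sum_k\chi\big(L(k-p_r)/N\big)\hat\zeta(k)\,e_{k-p_r}.
$$
They are independent stationary complex Gaussian fields, with $\EE|A_r(x)|^2=\lambda^2$ and spectrum in $\{|k|<N/L\}$. For $u_K$ we have
\begin{equation}\label{eq:Y}
\partial y_j(t)=(1-e^{t\Delta})\sum_{n\le K}Y_{j,n},\qquad Y_{j,n}=\sum_{r=1}^{L}\beta_{j,r}A_re_{p_r}.
\end{equation}
Set
$$
Q_n=\sum_{r=1}^L|A_r|^2,\qquad x_n=\frac1L\int_{\TT^3}Q_n .
$$
Then $\EE x_n=\lambda^2$ and $\EE\int Q_n^2=\lambda^4(L^2+L)$, so that $\EE x_n^2\le2\lambda^4$.

Let $\Pi_n$ be the Fourier projection onto the union of the balls $B_r$ of block $n$. For any trajectory $u=(y,w,z)$ define
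\begin{equation}\label{eq:xn}
x_n(u)=\frac1{L_n\eps_n^2N_n}\big\|(1-e^\Delta)^{-1}\Pi_n\partial y_2(1)\big\|^2 .
\end{equation}
This is a continuous function of $u$, and $x_n(u_K)=x_n$ for $n\le K$.

\subsection{Estimates for one block}

Let $\Omega_n$ be the union of the balls of radius $2N/L$ around the points $p_r+p_s$, $r\le s$. Let $\Omega'_n$ be the union of the balls of the same radius around the points $p_r$. The integers $3^r$ and $3^r+3^s$ are all distinct, so these balls are disjoint. By \eqref{eq:N}, they are also disjoint from the balls of the other blocks.

A product of two fields from block $n$ has spectrum in $\Omega_n$. A product of a field from block $n$ with a field from an earlier block has spectrum in $\Omega_n'$. For $u_K$, Plancherel's theorem therefore gives
\begin{equation}\label{eq:planch}
\|\partial w_1(t)\|^2+\|\partial w_2(t)\|^2=\sum_{n\le K}\big(G_n(t)+G_n'(t)\big),
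\end{equation}
where $G_n(t)\geq0$ and $G'_n(t)\ge0$ collect the frequencies in $\Omega_n$ and $\Omega'_n$ respectively.

\begin{lemma}\label{lem:block}
If the $N_n$ grow fast enough, then for all $n$ and all $t\in[1/2,1]$,
\begin{gather}
G_n(t)\ge\kappa_n(1-C/L_n)\,x_n^2,\qquad\EE G_n(t)\le\kappa_n(1+C/L_n)\lambda^4,\label{eq:G}\\
\EE G'_n(t)\le2^{-n}\lambda^4,\label{eq:cross}\\
\kappa_n(1-1/L_n)\,x_n\le\|(1-e^{t\Delta})Y_{4,n}\|^2\le\kappa_nx_n .\label{eq:quad}
\end{gather}
\end{lemma}

\begin{proof}
We first consider the stationary version of $G_n(t)$, namely
$$
G=\|\partial(-\Delta)^{-1}(Y_{1,n}Y_{2,n})\|^2+\|\partial(-\Delta)^{-1}(Y_{3,n}^2)\|^2 .
$$
We have
\begin{align*}
Y_{1,n}Y_{2,n}&=\eps^2N\Big(\sum_r3^rA_r^2e_{2p_r}+\sum_{r<s}(3^r+3^s)A_rA_se_{p_r+p_s}\Big),\\
Y_{3,n}^2&=\eps^2N\Big(\sum_r3^rA_r^2e_{2p_r}+\sum_{r<s}2\cdot3^{(r+s)/2}A_rA_se_{p_r+p_s}\Big).
\end{align*}
In each line the terms have disjoint spectra. On the ball around $p_r+p_s$, the symbol of $\partial(-\Delta)^{-1}$ has modulus $(1+O(1/L))/(N(3^r+3^s))$. With $\omega_{rs}=4\cdot3^{r+s}/(3^r+3^s)^2$, we obtain
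\begin{align*}
G&=\eps^4\big(1+O(1/L)\big)\Big(\frac12\sum_r\|A_r^2\|^2+\sum_{r<s}(1+\omega_{rs})\|A_rA_s\|^2\Big)\\
&=\eps^4\big(1+O(1/L)\big)\Big(\frac12\int Q_n^2+\sum_{r<s}\omega_{rs}\|A_rA_s\|^2\Big),
\end{align*}
where the $O(1/L)$ has a deterministic bound. Jensen's inequality gives $\int Q_n^2\ge L^2x_n^2$. Also $\sum_{r<s}\omega_{rs}\le2L$. Hence $G$ satisfies both bounds in \eqref{eq:G}.

Next we compare $G_n(t)$ with $G$. For a pair of frequencies $k,k'$ of block $n$, the factor $|k+k'|^{-2}$ in $G$ is replaced in $G_n(t)$ by
$$
\int_0^te^{-(t-\sigma)|k+k'|^2}(1-e^{-\sigma|k|^2})(1-e^{-\sigma|k'|^2})\,\dd\sigma .
$$
Since $|k|$, $|k'|$ and $|k+k'|$ are all at least $N$, the two factors differ by at most $3e^{-N^2/2}$ for $t\in[1/2,1]$. For fixed $L$, the number of pairs and the sizes of the frequencies are polynomial in $N$. The Fourier coefficients of the $A_r$ are bounded by $\sqrt{Lx_n}$. For $N$ large we therefore have, deterministically,
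\begin{equation}\label{eq:transient}
\big|\sqrt{G_n(t)}-\sqrt G\big|\le L^{-1}\sqrt\kappa\,x_n .
\end{equation}
Together with $\EE x_n^2\le2\lambda^4$, this proves \eqref{eq:G}.

The part of $w_j$ with spectrum in $\Omega'_n$ is driven by products $F(\sigma)$ of a field from block $n$ with a field from the earlier blocks. By independence and stationarity, $\EE\|F(\sigma)\|^2\le D_nN\lambda^4$. Here $D_n$ depends on $L_n$ and on the earlier blocks, but not on $N=N_n$. On $\Omega'_n$ we have $N\le|k|\le3^{L+1}N$, so $\partial e^{\sigma\Delta}$ has norm at most $3^{L+1}Ne^{-\sigma N^2}$ there. Duhamel's formula and Minkowski's inequality give $\EE G'_n(t)\le C9^LD_n\lambda^4/N$. This yields \eqref{eq:cross} for $N$ large.

Finally, $\|Y_{4,n}\|^2=\kappa_nx_n$, and $Y_{4,n}$ has spectrum in $\{|k|\ge N\}$. This gives \eqref{eq:quad} for $N$ large.
\end{proof}

\subsection{A constraint satisfied on the support}

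Consider the continuous functional
$$
\Phi(u)=2\int_{\TT^3}\Big((z_1-2\lambda^2z_2)(1,x)-(z_1-2\lambda^2z_2)(\tfrac12,x)\Big)\,\dd x .
$$
Integrating the equations for $z_1$ and $z_2$, we find $\Phi(u_K)=R_K-d_K$. Here $d_K$ is deterministic and
$$
R_K=2\int_{1/2}^1\Big(\|\partial w_1(t)\|^2+\|\partial w_2(t)\|^2-2\lambda^2\|\partial y_4(t)\|^2\Big)\dd t+\lambda^4\sum_{n\le K}\kappa_n .
$$
We now use \eqref{eq:Y}, \eqref{eq:planch} and Lemma~\ref{lem:block}, together with the inequality $x^2\le2(x-\lambda^2)^2+2\lambda^4$. If $m_0$ is large enough that $2C/L_n\le1/2$, then
\begin{align*}
R_K&\ge\sum_{n\le K}\kappa_n\Big((x_n-\lambda^2)^2-\frac C{L_n}x_n^2\Big)
\ge\frac12\sum_{n\le K}\kappa_n(x_n-\lambda^2)^2-2C\lambda^4\sum_n\frac{\kappa_n}{L_n},\\
\EE R_K&\le\lambda^4\Big(1+(C+2)\sum_n\frac{\kappa_n}{L_n}\Big).
\end{align*}
By \eqref{eq:kappa}, the $R_K$ are uniformly bounded below and have bounded expectations. They are therefore tight. The $\Phi(u_K)$ are tight as well, since they converge in law. Hence $d_K$ is bounded.

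There is thus a constant $C_\lambda$ such that, for all $J\le K$, the trajectory $u_K$ lies almost surely in the closed set
$$
\Big\{u:\ \frac12\sum_{n\le J}\kappa_n\big(x_n(u)-\lambda^2\big)^2\le\Phi(u)+C_\lambda\Big\}.
$$
Letting $K\to\infty$ shows that this set contains $\Sigma_\lambda$. Letting $J\to\infty$ then gives
\begin{equation}\label{eq:constraint}
\sum_n\kappa_n\big(x_n(u)-\lambda^2\big)^2<\infty\qquad\text{for every }u\in\Sigma_\lambda .
\end{equation}

If $y_2(1)\in H^1$, then $x_n(u)\to0$ by \eqref{eq:xn} and \eqref{eq:N}. Since $\sum_n\kappa_n=\infty$, this contradicts \eqref{eq:constraint}, which proves (i). If $u\in\Sigma_\lambda\cap\Sigma_{\lambda'}$, then \eqref{eq:constraint} holds for both $\lambda$ and $\lambda'$, with the same numbers $x_n(u)$. Hence $(\lambda^2-\lambda'^2)^2\sum_n\kappa_n<\infty$, and so $\lambda=\lambda'$. This proves (ii). \qed

\section{Appendix}

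\begin{lemma}\label{lem:malcev}
Let $\G_0$ be a closed connected subgroup of $\G$, of codimension $m$. There are polynomial maps $\pi:\G\to\RR^m$ and $s:\RR^m\to\G$ such that $\pi\circ s=\mathrm{id}$, $s(0)=1$, and $\pi$ induces a homeomorphism from $\G/\G_0$ onto $\RR^m$.
\end{lemma}

\begin{proof}
Since $\G$ is unipotent, it is a simply connected nilpotent Lie group. Its exponential map is a bijection which is polynomial, with polynomial inverse, in the coordinates $g(\tau)$. Complete a weak Malcev basis of the Lie algebra of $\G_0$ to one of the Lie algebra of $\G$, by adding vectors $V_1,\dots,V_m$ \cite[Theorem 1.1.13]{CG}. Set $s(x)=\exp(x_mV_m)\cdots\exp(x_1V_1)$. By \cite[Proposition 1.2.8]{CG} and inversion in the group, $(x,k)\mapsto s(x)k$ is a polynomial bijection from $\RR^m\times\G_0$ onto $\G$, with polynomial inverse. Let $\pi$ be the first component of this inverse.
\end{proof}

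\begin{lemma}\label{lem:steinitz}
Let $(v_j)$ be any sequence in $\RR^n$, and let $W=\{\ell:\sum_j|\ell\cdot v_j|<\infty\}$. For every $M$, the subspace $W^\perp$ is contained in the closure of the set of finite sums $\sum_{j>M}\theta_jv_j$ with $|\theta_j|\le1$.
\end{lemma}

\begin{proof}
The set of these sums is convex, and the supremum of $\ell$ over it is $\sum_{j>M}|\ell\cdot v_j|$. If some $w\in W^\perp$ were not in its closure, there would be an $\ell$ with $\ell\cdot w>\sum_{j>M}|\ell\cdot v_j|$. The sum would then be finite. So $\ell\in W$ and $\ell\cdot w=0$, which is a contradiction.
\end{proof}

\end{document}
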